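\documentclass[reqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\Mmax}{M_{\mathrm{max}}}
\newcommand{\Mint}{M_{\mathrm{int}}}
\newcommand{\Mext}{M_{\mathrm{ext}}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\rg}{\mathring{\gamma}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textbf{Step #1:}}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title{The inextendibility of the Schwarzschild spacetime\\ without a continuous metric}
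\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sbierski showed that the maximal analytic Schwarzschild spacetime has no extension with a continuous metric. We remove the continuity assumption in two ways. First, we show that the singularity already obstructs extensions of the causal order: it cannot be reached in any topological chart in which the light cones lie between two fixed cones. Neither a metric on the extension nor differentiability of the embedding is needed. This yields a global inextendibility theorem which contains Sbierski's. Second, we find the exact threshold for extensions of the connection. In $d+1$ dimensions, and with no condition on the metric, there is an extension with Christoffel symbols in $L^p_{\loc}$ if and only if $p<d$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(\Mmax,g)$ be the maximal analytic Schwarzschild spacetime of dimension $d+1$, where $d\geq3$. By a theorem of Sbierski \cite{Sb1}, it is not isometric to a proper open subset of a connected manifold with a continuous Lorentzian metric. We establish the following two results. The terms used in them are defined in Section \ref{SecDef}.

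\begin{thmA}
Let $\iota:\Mmax\hookrightarrow\tM$ be a topological embedding into a connected topological manifold of dimension $d+1$.
\begin{enumerate}
\item[(i)] If the image of a timelike curve along which $r\to0$ converges to a point of $\tM$, then there is no chart around this point in which the light cones lie between two fixed cones.
\item[(ii)] Suppose that every boundary point of $\iota(\Mmax)$ has a chart in which the light cones lie between two fixed cones and proper time is bounded by a multiple of coordinate time. Then $\iota$ is onto.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $1\leq p\leq\infty$. The spacetime $\Mmax$ has an extension with Christoffel symbols in $L^p_{\loc}$ if and only if $p<d$. For $p<d$, the set added by any such extension has vanishing $(d+1-p)$-dimensional Hausdorff measure.
\end{thmB}

A continuous Lorentzian metric provides the charts required in Theorem A, so (ii) contains the theorem of \cite{Sb1}. It also covers continuous Lorentz--Finsler spacetimes, and embeddings which preserve causal curves and their lengths without being differentiable. Part (i) does not refer to lengths at all.

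Theorem B is independent of the $C^0$ theorem, since it allows the metric to be unbounded and to degenerate. Through the Sobolev embedding, \cite{Sb1} excludes non-degenerate metrics in $W^{1,q}_{\loc}$ for $q>d+1$. Theorem B goes below this range. For instance, it excludes $g\in W^{1,d}_{\loc}$ with $g^{-1}\in L^\infty_{\loc}$. By the Sobolev and H\"older inequalities it also excludes $g,g^{-1}\in W^{1,q}_{\loc}$ for $q\geq\frac{2d(d+1)}{2d+1}$, which is $q\geq\frac{24}{7}$ in four dimensions.

Questions of this kind come from strong cosmic censorship. Christodoulou \cite{Ch} proposed to exclude extensions with square integrable Christoffel symbols, because the Einstein equations make sense weakly for them. It is customary to demand a continuous metric as well, see \cite{CS}. Our results show what this demand does for Schwarzschild. If it is dropped, then $\Mmax$ \emph{can} be extended with square integrable Christoffel symbols and vanishing distributional Ricci tensor (Section \ref{SecEx}). Every such extension, however, only adds a set of vanishing $(d-1)$-dimensional measure.

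\subsection{Earlier work}

The proof in \cite{Sb1} was shortened in \cite{Sb2}, using the description of the boundary in \cite{GL,GLS}. The spacelike diameter and its variants have since been applied to expanding singularities \cite{CK}, to Kasner \cite{Mi}, to warped product black holes \cite{Mo,Gu1} and to Vaidya spacetimes \cite{MSS}. These works assume a continuous metric and a differentiable isometric embedding. The mechanism is that lengths diverge in $M$ but stay bounded in a chart, and it is unavailable once only the cones are controlled. For the Kerr ring, Gunara \cite{Gu2} has a conformally invariant obstruction. It relies on closed causal curves, of which Schwarzschild has none. Inextendibility as a Lorentz--Finsler space \cite{MS} or as a Lorentzian length space \cite{GKS} has been derived from timelike geodesic completeness, which fails here.

At the level of the connection, Sbierski \cite{Sb3} used holonomy to exclude Lipschitz extensions. Cameron and Sbierski \cite{CS} exclude spherically symmetric $C^0\cap W^{1,s}_{\loc}$-extensions of certain weak null singularities. In the other direction, Schwarzschild has been continued to $r=0$ as a distribution with a source (see \cite{HS}), and with a degenerate metric by a power law change of coordinates \cite{St}. Our examples use changes of coordinates of the latter type.

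\subsection{Sketch of the proofs}

For Theorem A we first show, following the localisation strategy of \cite{Sb1,Sb2}, that the chart contains a neighbourhood of a piece of the singularity. The new step is a counting argument. Let $s$ be the proper time left until $r=0$, and put $a=|g_{tt}|^{1/2}$. We cover a layer at time $s$ by causal diamonds whose size in the chart is $\delta$. In $\Mmax$ they can be boosted arbitrarily. Nevertheless the breadth $b$, the height $H$ and the shadow on the singularity of each diamond satisfy $b^{d-1}H\lesssim s\,|\text{shadow}|$. A curve of constant $(t,\omega)$ meets only $O(\delta^{-1})$ diamonds, so $\sum b^{d-1}H\lesssim s/\delta$. On the other hand, $t$ changes by a fixed amount along many rows of diamonds, which gives $\sum b^{d-1}H\gtrsim a^{d-1}s/\delta$. Hence $a$ is bounded, which is false. This is a Lorentzian form of the length--area method for quasiconformal maps, compare \cite{Pa}.

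For Theorem B we show that, in the mean, the Christoffel symbols are at least as large as the inverse distance near every added point. The volume near $r=0$ is too small for a positive measure of geodesics to arrive there with bounded coordinate velocity and bounded $\det g$. Therefore the conservation laws of the geodesic flow hold weakly on the whole extension. At a point where the Christoffel symbols are smaller than claimed, velocity averaging shows that the Killing fields grow more slowly than any power. They control $r$, and this forces the point to lie in $\Mmax$. The exponent $d$ then comes from topology: the added set must have positive length.

\subsection{Optimality and open questions}

Section \ref{SecEx} shows that neither of the two cone bounds can be omitted from Theorem A. The bound on proper time is needed in (ii), because of the conformal extension across null infinity. We do not know the optimal $q$ for extensions with $g,g^{-1}\in W^{1,q}_{\loc}$. Both proofs use the symmetries of $\Mmax$ (but none of the extension), and it would be interesting to find the critical exponent for singularities without Killing fields.

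\subsection{Outline of the paper}

Section \ref{SecDef} defines the two classes of extensions. Section \ref{SecSchw} reduces Theorems A and B to two local statements and gives the examples. The first local statement is proved in Sections \ref{SecShadow} and \ref{SecPfA}, the second in Sections \ref{SecFlow} and \ref{SecPfB}.

\section{Definitions}\label{SecDef}

Manifolds are Hausdorff, second countable and without boundary. Let $(M,g)$ be a smooth time-oriented Lorentzian manifold of dimension $n=d+1$, topologically embedded in a connected $n$-manifold $\tM$. We identify $M$ with its image, which is open by invariance of domain. We also identify points in a chart with their coordinates.

Timelike curves in $M$ are piecewise smooth on compact intervals, and $L$ denotes their length. For open $V\subseteq M$, the set $I^+(x,V)$ is the timelike future of $x$ within $V$. We write $x\ll y$ for $y\in I^+(x,M)$. A \emph{future chain} is a continuous curve $c$ with $c(s)\ll c(s')$ for $s<s'$, and past chains are defined dually. A spacetime is \emph{future one-connected} if any two future directed timelike curves with the same endpoints are homotopic through such curves.

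\subsection{Extensions of the causal order}

For $\lambda>0$ put $C_\lambda=\{(x_0,\underline x)\in\R\times\R^d : |\underline x|<\lambda x_0\}$.

\begin{definition}\label{DefCone}
In a topological chart $\tilde U$ of $\tM$, \emph{the light cones lie between two fixed cones} if there is $A\geq1$ such that each component $W$ of $\tilde U\cap M$ satisfies the following, for one of its two time orientations.
\begin{enumerate}
\item[(a)] If $y\in I^+(x,W)$, then $y-x\in C_A$.
\item[(b)] If $y-x\in C_{1/A}$ and the straight segment from $x$ to $y$ lies in an open set $V\subseteq W$, then $y\in I^+(x,V)$.
\end{enumerate}
\emph{Proper time is bounded by a multiple of coordinate time} if, in addition,
\begin{enumerate}
\item[(c)] $L(c)\leq A(y_0-x_0)$ for each future directed timelike curve $c$ in $W$ from $x$ to $y$.
\end{enumerate}
\end{definition}

These conditions survive shrinking the chart, translations, spatial rotations and the reflection $x_0\mapsto-x_0$. By reflecting, we can make the orientation in (a)--(c) agree with that of $M$ on any one component $W$.

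\begin{remark}
Let $\tM$ be smooth and carry a continuous field of closed, sharp, convex cones with non-empty interior. Suppose that the embedding and its inverse take continuous causal curves to continuous causal curves. Each point then has a chart in which the cones lie between two constant ones. This gives (a). It also gives (b), because the interior of the causal future in the smooth spacetime $V$ is the timelike future. If lengths are preserved and are measured in $\tM$ by a continuous Lorentzian metric or Lorentz--Finsler function, then (c) holds too. No causality condition on $\tM$ is involved.
\end{remark}

The next lemma is the homotopy argument of \cite{Sb1}.

\begin{lemma}\label{LemHom}
Assume (a). Let $c$ be a future directed timelike curve in $W$ from $p$ to $q$, and suppose that the compact set $(p+\overline{C_A})\cap(q-\overline{C_A})$ lies in the range of the chart. Then every curve which is homotopic to $c$ through timelike curves from $p$ to $q$ lies in $W$.
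\end{lemma}

\begin{proof}
The set of homotopy parameters whose curves lie in $\tilde U$ is non-empty and open. These curves lie in $W$, and thus by (a) in the stated compact set. So the set of parameters is closed as well.
\end{proof}

\subsection{Extensions of the connection}

\begin{definition}
Let $\tM$ and the embedding be smooth, and put $E=\tM\setminus M$. In a smooth chart of $\tM$, let $\Gamma$ denote the Christoffel symbols of $g$, set equal to zero on $E$. We call $\tM$ an \emph{extension with Christoffel symbols in $L^p_{\loc}$} if $E\neq\emptyset$ and $\Gamma\in L^p_{\loc}$ in every chart.
\end{definition}

Nothing is prescribed on $E$. Thus a non-existence result for this class applies to any stronger notion of extension. In a chart, $|\cdot|$ is the Euclidean norm of the components and $B_\rho(x)$ is a Euclidean ball.

\section{The inextendibility of the Schwarzschild spacetime}\label{SecSchw}

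\subsection{The Schwarzschild spacetime}

Fix $m>0$, put $D(r)=1-2mr^{2-d}$, and let $\rg$ be the round metric on $\Sd$. In Kruskal coordinates
\[
g=g_Q+r^2\rg,\qquad g_Q=-\Omega(r)(du\otimes dv+dv\otimes du),\qquad -uv=F(r),
\]
where $\Omega$ and $F$ are smooth on $(0,\infty)$ with $\Omega,F'>0$. The manifold $\Mmax=\{uv<-F(0^+)\}\times\Sd$ is diffeomorphic to $\R^2\times\Sd$, and $\partial_u+\partial_v$ is future directed. Where $uv\neq0$ we have $g_Q=-D\,dt^2+D^{-1}dr^2$, with $t$ a positive multiple of $\log|v/u|$. We write $\Mint=\{u,v>0\}$ and $\Mext=\{u<0<v\}$.

We use the following facts from \cite[Sections 4.2, 4.3 and 6]{Sb1}.
\begin{enumerate}
\item[(F1)] A future inextendible timelike curve either ends up in $\Mint$ with $r\to0$, or, possibly after exchanging $u$ and $v$, ends up in $\Mext$ with $v\to\infty$.
\item[(F2)] $\Mext$ is future one-connected. Along a future directed timelike curve in $\Mext$ with $v\to\infty$, the Lorentzian distance in $\Mext$ from the initial point tends to infinity.
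\item[(F3)] $\Mint\cap\{r<r_0\}$ is future one-connected for small $r_0$.
\end{enumerate}

On $\Mint$ put $a=|D|^{1/2}$ and $\sigma=\int_0^r a^{-1}dr$. Then $g=-d\sigma^2+a^2dt^2+r^2\rg$. Regarding $a$ and $r$ as functions of $\sigma$, we have
\begin{equation}\label{Asymp}
r\simeq\sigma^{2/d},\qquad a\simeq\sigma^{-(d-2)/d},\qquad ar^{d-1}\simeq\sigma\qquad\text{as }\sigma\to0 .
\end{equation}
Let $\pi:\Mint\to Y=\R\times\Sd$ be the projection to $(t,\omega)$, and give $Y$ the product metric. The function $R(\sigma)=\int_0^\sigma\min(a,r)^{-1}d\sigma'$ is finite by \eqref{Asymp}, and
\begin{equation}\label{Reach}
p\ll q\quad\Longrightarrow\quad\sigma(q)<\sigma(p)\quad\text{and}\quad\dist(\pi p,\pi q)\leq R(\sigma(p))-R(\sigma(q)).
\end{equation}
Hence a future chain converges in $\Mint$ unless $\sigma\to0$. A past chain converges in $\Mint$ if it stays away from the horizon value of $\sigma$.

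\subsection{The main theorems}

Theorems A and B rest on the following local statements.

\begin{theorem}\label{ThmInt}
Let $\Mint$ be topologically embedded in an $n$-manifold $\tM$. Let $\gamma:[-1,0)\to\Mint$ be a future directed timelike curve with $r\to0$ which converges to $\tilde p\in\tM$. Then no chart around $\tilde p$ satisfies (a) and (b).
\end{theorem}

\begin{theorem}\label{ThmDens}
Let $\tM$ be an extension of $\Mmax$ with Christoffel symbols in $L^1_{\loc}$. Then for every $x\in E$ and every chart around $x$,
\[
\limsup_{\rho\to0}\ \rho^{-d}\int_{B_\rho(x)}|\Gamma|>0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem A from Theorem \ref{ThmInt}]
Part (i) follows by restricting $\iota$ to $\Mint$, if necessary after the time reversing isometry $(u,v)\mapsto(-u,-v)$.

For (ii), suppose that $\tilde p$ is a boundary point, and take a chart around it with convex range satisfying (a)--(c). Choose $q\in\tilde p-C_{1/A}$ in the chart, and then $q'\in(q+C_{1/A})\cap\Mmax$ close to $\tilde p$. If $q\in\Mmax$, consider the segment from $q$ to $\tilde p$. Otherwise consider the segment from $q'$ to $q$. In both cases the segment starts in a component $W$ and has a first point $\tilde p'$ outside $\Mmax$.

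By (b) we can join a sequence of points of the segment tending to $\tilde p'$ into a timelike curve $\gamma$ in $W$. By (a), $\gamma$ converges to $\tilde p'$. We may assume that $\gamma$ is future directed, and it is then future inextendible in $\Mmax$. Part (i) excludes the first case of (F1), so $\gamma$ ends up in $\Mext$ with $v\to\infty$.

Fix a point $p$ of $\gamma$ close to $\tilde p'$. By (F2) and Lemma \ref{LemHom}, all timelike curves in $\Mext$ from $p$ to later points of $\gamma$ lie in $W$. Their lengths are bounded by (c). This contradicts the second part of (F2).
\end{proof}

\begin{proof}[Proof of Theorem B from Theorem \ref{ThmDens}]
Extensions for $p<d$ are constructed in Section \ref{SecEx}. Now let $\Gamma\in L^p_{\loc}$ with $1\leq p\leq d$. By Theorem \ref{ThmDens} and H\"older's inequality,
\[
\limsup_{\rho\to0}\rho^{p-n}\int_{B_\rho(x)}|\Gamma|^p>0\qquad\text{for all }x\in E .
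\]
For a locally integrable function $|\Gamma|^p$, the points with this property form an $\mathcal H^{n-p}$-null set \cite[Section 2.4.3]{EG}. So $\mathcal H^{n-p}(E)=0$.

It remains to exclude $p=d$, which also covers all larger $p$. In this case $\mathcal H^1(E)=0$. Identify $\Mmax$ with $\R^2\times\Sd$ and put $M_j=\{|z|>j\}\times\Sd$. Each $M_j$ is connected and has compact complement in $\Mmax$. Since $\Mmax$ is dense, $M_j$ accumulates at every point of $E$.

Let $x\in E$. For almost every small radius, the coordinate ball $B$ around $x$ satisfies $\partial B\cap E=\emptyset$ and $B\cap\Mmax\subseteq M_1$. The compact set $\partial B$ misses $M_j$ for large $j$. Hence $M_j\subseteq B$, and so $E\subseteq\overline B$. As $B$ can be arbitrarily small, $E=\{x\}$. We obtain $M_j\subseteq B\setminus\{x\}\subseteq M_1$. The set in the middle is simply connected, whereas the inclusion $M_j\subseteq M_1$ induces an isomorphism $\mathbb Z\to\mathbb Z$ of fundamental groups. This is a contradiction.
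\end{proof}

\subsection{Examples}\label{SecEx}

\subsubsection*{Extensions with Christoffel symbols in $L^p_{\loc}$ for $p<d$}

Let $0<k<2/d$. On $\Mint\cap\{r<r_0\}$, with $r_0$ small, use the coordinates $(t,\varrho\omega)\in\R\times\R^d$, where $\varrho=r^{1/k}$. Attach the line $\{\varrho=0\}$ to $\Mmax$ by means of this chart. The result is a connected Hausdorff manifold. We have $g=\alpha\,dt^2-\beta\,d\varrho^2+\varrho^{2k}\rg$ with
\[
\alpha\simeq\varrho^{-k(d-2)},\qquad\beta\simeq\varrho^{kd-2},\qquad|\alpha'/\alpha|+|\beta'/\beta|\lesssim\varrho^{-1}.
\]
The Cartesian Christoffel symbols are the components of the difference between the connections of $g$ and of $dt^2+d\varrho^2+\varrho^2\rg$. In a Euclidean orthonormal polar frame these components are $O(\varrho^{-1})$, except for
\[
\Gamma^\varrho_{tt}=\frac{\alpha'}{2\beta}=O\big(\varrho^{1-2k(d-1)}\big),\qquad
\Gamma^\varrho_{AB}=\Big(\frac{k\varrho^{2k-3}}{\beta}+\frac1\varrho\Big)\delta_{AB}=O\big(\varrho^{-1-k(d-2)}\big).
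\]
As $kd<2$, it follows that $|\Gamma|\lesssim\varrho^{-1-k(d-2)}$. This is in $L^p_{\loc}$ when $p(1+k(d-2))<d$. For any given $p<d$, that holds if $k$ is small.

If moreover $k<\frac12$, then $\Gamma\in L^2_{\loc}$, so the Ricci tensor is defined as a distribution. It vanishes, since cutting off a test function at $\varrho\simeq\varepsilon$ produces an error $O(\varepsilon^{(d-2)(1-k)})$ in the terms containing $\partial\Gamma$. The metric is locally integrable but unbounded. Its inverse is continuous and vanishes on the added line.

\subsubsection*{Extensions with only one of the two cone bounds}

Use $x_0=-r^k$ together with local coordinates on $Y$, and attach the region $\{x_0\geq0\}\times Y$ to $\Mmax$. Near $r=0$, timelike vectors satisfy $|dt|\lesssim r^{d-2}|dr|$ and $|d\omega|\lesssim r^{d/2-2}|dr|$. Thus (a) and (c) hold for $k=\frac d2-1$. Conversely, a non-zero vector with $|dt|+|d\omega|\leq c\,r^{d-2}|dr|$ is timelike if $c$ is small. Thus (b) holds for $k=d-1$.

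\section{The shadow of a causal diamond}\label{SecShadow}

In this section and the next we work in $\Mint$, and $|\cdot|$ applied to a subset of $Y$ is its measure. For $p\ll q$ we call $\pi(\Delta)$ the \emph{shadow} of the diamond $\Delta=I^+(p,\Mint)\cap I^-(q,\Mint)$. The next estimate is uniform in the boost of the diamond.

\begin{proposition}\label{PropShadow}
There are $s_*,C>0$, depending only on $d$ and $m$, with the following property. Let $s<s_*$ and let $p\ll q$ lie in $\{s/2\leq\sigma\leq3s\}$. Put
\[
H=\sigma(p)-\sigma(q),\qquad b=\sup\big\{a(s)\,|t(x)-t(x')| \;:\; x,x'\in\Delta,\ \sigma(x)=\sigma(x')\big\}.
\]
Then $b^{d-1}H\leq Cs\,|\pi(\Delta)|$.
\end{proposition}

\begin{proof}
All implicit constants depend only on $d$ and $m$.

\step{1} We pass to a model with flat slices.
\medskip

Let $\omega_p,\omega_q$ be the angular positions of $p,q$. Take Fermi coordinates $(\theta,\zeta)\in\R\times\R^{d-2}$ along a great circle, such that $\omega_p=(0,0)$ and $\omega_q=(\dist(\omega_p,\omega_q),0)$. Near $\omega_p$ we have $\rg\leq d\theta^2+|d\zeta|^2$, and the two volume forms are comparable. Consider the globally hyperbolic metric
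\[
g_1=-d\sigma^2+k_\sigma,\qquad k_\sigma=a^2dt^2+r^2(d\theta^2+|d\zeta|^2),\qquad(t,\theta,\zeta)\in\R^d .
\]
By \eqref{Asymp}, $k_\sigma\simeq k_s$ for $s/2\leq\sigma\leq3s$.

The map $\Psi(\sigma,t,\omega)=(\sigma,t,\dist(\omega,\omega_p),0)$ fixes $p$ and $q$. It takes $g$-timelike curves to Lipschitz curves which are $g_1$-timelike almost everywhere. Conversely, \eqref{Reach} holds for $g_1$ too. So for small $s$ the $g_1$-diamond $\Delta_1$ of $p$ and $q$ lies in the Fermi chart, and then $\Delta_1\subseteq\Delta$.

Let $\tau>0$ be the $g_1$-distance from $p$ to $q$. It is realised by a timelike geodesic $\sigma\mapsto(\sigma,y(\sigma))$, see \cite[Chapter 14]{ON}. Put $e=(1-|y'|_{k_\sigma}^2)^{-1/2}$. The covector $P=e\,k_\sigma(y',\cdot)$ is constant, and $e^2=1+|P|^2_{k_\sigma}$. Hence $e$ varies only by a bounded factor, and $\tau=\int e^{-1}d\sigma\simeq H/e$.

\step{2} We show that $b\lesssim\tau$.
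\medskip

Let $x,x'\in\Delta$ have the same value of $\sigma$. Apply $\Psi$ to timelike curves from $p$ to $q$ through $x$ and through $x'$, and write the results as $y_1(\sigma)$ and $y_2(\sigma)$. By the parallelogram law, $\bar y=\frac12(y_1+y_2)$ satisfies $1-|\bar y'|^2_{k_\sigma}\geq\frac14|y_1'-y_2'|^2_{k_\sigma}$. So $\bar y$ defines a causal curve from $p$ to $q$, and
\[
\tau\geq\frac12\int|y_1'-y_2'|_{k_\sigma}\,d\sigma\gtrsim a(s)\,|t(x)-t(x')| .
\]

\step{3} We show that the $k_s$-volume of $\pi(\Delta_1)$ is $\gtrsim\tau^{d-1}H$.
\medskip

Let $J$ be the middle third of $[\sigma(q),\sigma(p)]$. Let $\chi$ be piecewise linear, equal to $1$ on $J$ and to $0$ at both ends, with $|\chi'|\leq3/H$.

Suppose first that $|P|_{k_s}\geq1$. Every $\eta\in\ker P$ is $k_\sigma$-orthogonal to $y'$ for all $\sigma$. Therefore
\[
1-|(y+\chi\eta)'|^2_{k_\sigma}=e^{-2}-\chi'^2|\eta|^2_{k_\sigma},
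\]
which is positive when $|\eta|_{k_s}\leq c\tau$ with $c$ small. So $\pi(\Delta_1)$ contains $y(\sigma)+\eta$ for all such $\eta$ and all $\sigma\in J$. Moreover $P(y')=|P|^2_{k_\sigma}/e\gtrsim|P|_{k_s}$. Thus $y|_J$ moves monotonically across the hyperplanes parallel to $\ker P$, by a $k_s$-distance $\gtrsim H$. Fubini's theorem gives the claim.

If $|P|_{k_s}\leq1$, then $|y'|_{k_\sigma}$ is bounded away from $1$. The curve $y+\chi\eta$ is then timelike for every $\eta\in\R^d$ with $|\eta|_{k_s}\leq cH$. So $\pi(\Delta_1)$ contains a $k_s$-ball of radius $cH$, and the claim follows from $H\geq\tau$.

Finally, the $k_s$-volume is comparable to $ar^{d-1}\simeq s$ times the measure on $Y$. Steps 2 and 3 together prove the proposition.
\end{proof}

\section{Proof of Theorem \ref{ThmInt}}\label{SecPfA}

Assume that a chart centred at $\tilde p$ satisfies (a) and (b). We derive a contradiction in four steps.

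\step{1} We describe the boundary and the level sets of $\sigma$ as graphs.
\medskip

Put $\sigma_1=\sigma(\gamma(-1))$ and $y_*=\lim\pi\circ\gamma$. The set $K=\{\sigma=\sigma_1,\ \dist(\pi,y_*)\leq3R(\sigma_1)\}$ is compact in $\Mint$. Shrink the chart so that it misses $K$ and has the range $Q=(-\varepsilon,\varepsilon)\times B$, where $B=\{|y|<\varepsilon/(2A)\}$. Let $W$ be the component of $Q\cap\Mint$ which contains the end of $\gamma$. We may assume that its orientation in (a) and (b) is that of $\Mint$. Put
\[
N=\{q\in W:\sigma(q)<\sigma_1,\ \dist(\pi q,y_*)<2R(\sigma_1)\}.
\]
We claim that
\begin{equation}\label{Past}
q\in N,\ x\in(q-C_{1/A})\cap Q\quad\Longrightarrow\quad x\in W,\ \sigma(x)<\sigma_1,\ x\ll q .
\end{equation}
Indeed, follow the segment from $q$ towards $x$. While it stays in $\Mint$, it lies in $W$ and is a past chain by (b). It cannot reach $\{\sigma=\sigma_1\}$, since by \eqref{Reach} it would do so in $K$. It therefore cannot leave $\Mint$, and \eqref{Past} follows.

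The end of $\gamma$ lies in $N$ and converges to $0$. Each $x\in Q$ with $x_0\leq-\varepsilon/2$ lies in $-C_{1/A}$, and hence in $\gamma(s)-C_{1/A}$ for $s$ near $0$. By \eqref{Past} and \eqref{Reach}, such an $x$ belongs to $W$, with $\sigma(x)<\sigma_1$ and $\dist(\pi x,y_*)<R(\sigma_1)$.

For $y\in B$, let $\ell_y=(-\varepsilon,f(y))\times\{y\}$ be the maximal vertical segment of this form in $Q\cap\Mint$. It is a future chain, so it lies in $N$ by \eqref{Reach}. If $f(y)>\varepsilon/2$, then \eqref{Past} with $q=(\varepsilon/2,y)$ would give $\tilde p\in\Mint$. Thus $|f|\leq\varepsilon/2$. The upper endpoint of $\ell_y$ is not in $\Mint$, so $\sigma\to0$ along $\ell_y$. By \eqref{Past}, $f$ is $A$-Lipschitz. Hence $S=\bigcup_y\ell_y$ is an open subset of $W$.

Let $B_1$ be a ball around $0$ with $\overline{B_1}\subseteq B$. For all small $s>0$ and all $y\in\overline{B_1}$, the segment $\ell_y$ meets $\{\sigma=s\}$ exactly once, at a height $f_s(y)$. No two points of a level set are timelike related, so $f_s$ is $A$-Lipschitz by \eqref{Past}. The maps
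\[
\beta_s:\overline{B_1}\to Y,\qquad\beta_s(y)=\pi\big(f_s(y),y\big),
\]
are continuous and injective. By \eqref{Reach} they converge uniformly as $s\to0$ to a continuous map $\beta_0$.

\step{2} We show that $\beta_0$ is injective.
\medskip

Let $\beta_0(y)=\beta_0(y')$. Take $p\in\ell_y$ and a later point $p_1\in\ell_y$. For small $s$, the point of $\ell_y$ on $\{\sigma=s\}$ is taken to the point of $\ell_{y'}$ on $\{\sigma=s\}$ by a $t$-translation and a rotation. These tend to the identity as $s\to0$, so eventually they map $p_1$ into $I^+(p,\Mint)$. Hence $p\ll p'$ for some $p'\in\ell_{y'}$. In the same way $p'\ll q$ for some $q\in\ell_y$.

By (b), $p$ and $q$ are joined by a timelike curve in $W$. If $p$ is close to the top of $\ell_y$, then (F3) and Lemma \ref{LemHom} show that every timelike curve from $p$ to $q$ lies in $W$. In particular this holds for a curve through $p'$. Now (a) gives $|y-y'|\leq A(q_0-p_0)\leq A(f(y)-p_0)$. Letting $p_0\to f(y)$ yields $y=y'$.

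\step{3} We locate a neighbourhood of a piece of the singularity in the chart.
\medskip

By Step 2, $\beta_0(0)$ has a bounded connected open neighbourhood $O\subseteq Y$ whose closure misses $\beta_0(\partial B_1)$. For small $s$ we have $\beta_s(0)\in O$ and $\beta_s(\partial B_1)\cap O=\emptyset$. The set $O\cap\beta_s(B_1)=O\cap\beta_s(\overline{B_1})$ is then non-empty and closed in $O$. It is open by invariance of domain, so it equals $O$. Thus there is $s_1>0$ with
\begin{equation}\label{Box}
\{\sigma<s_1\}\cap\pi^{-1}(O)\subseteq S .
\end{equation}

Choose a ball $B_2\subseteq B_1$ around $0$ and an open set $O'$ such that $\beta_0(\overline{B_2})\subseteq O'$ and $\overline{O'}\subseteq O$. By Step 2 and invariance of domain, $\beta_0(B_2)$ is open. Hence $t\circ\beta_0$ takes different values at two points $y^1,y^2\in B_2$. After a spatial rotation, $y^2-y^1=(l,0,\dots,0)$ with $l>0$. There are $\vartheta,c_0>0$ such that the balls $B_{2\vartheta}(y^i)$ lie in $B_2$ and, for all small $s$,
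\begin{equation}\label{Var}
|t(\beta_s(y))-t(\beta_s(y'))|\geq c_0\qquad\text{for }y\in B_{2\vartheta}(y^1),\ y'\in B_{2\vartheta}(y^2).
\end{equation}

\step{4} We count diamonds.
\medskip

Let $s$ be so small that $3s<\min(s_*,s_1)$ and $R(3s)<\dist(O',Y\setminus O)$. We also require that \eqref{Var} and $\beta_{s'}(\overline{B_2})\subseteq O'$ hold for all parameters $s'\leq3s$. Let $0<\delta<\min(\vartheta,l)$ be small depending on $s$. The constants $c,C$ below depend on neither $s$ nor $\delta$.

Put $J=\lfloor l/\delta\rfloor$. For $s'\in[s,2s]$, for $0\leq j\leq J$ and for $\eta\in\delta\mathbb Z^{d-1}$ with $|\eta|<\vartheta$, set
\[
y_{j,\eta}=y^1+(j\delta,\eta)\in B_2,\qquad x_{j,\eta}(s')=\big(f_{s'}(y_{j,\eta}),y_{j,\eta}\big).
\]
For $j<J$, choose a point $z=z(j,\eta,s')\in\delta\mathbb Z\times\{y_{j,\eta}\}$ within distance $\delta$ of $x_{j,\eta}(s')$. Let $Z$ be the finite set of points chosen. For $z\in Z$ put
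\[
z^\pm=z\pm(4A\delta,0,\dots,0),\qquad\Delta_z=I^+(z^-,\Mint)\cap I^-(z^+,\Mint).
\]

To see that this makes sense, note that all $x_{j,\eta}(s')$ lie in the compact set
\[
\{\underline x\in\overline{B_2},\ f_{2s}(\underline x)\leq x_0\leq f_s(\underline x)\}.
\]
This set is contained in the open set $S\cap\{s/2<\sigma<3s\}\cap\pi^{-1}(O')$. For small $\delta$, so is the ball of radius $5A\delta$ around each $z\in Z$. Since $f_{s'}$ is $A$-Lipschitz, (b) gives
\begin{equation}\label{Both}
x_{j,\eta}(s'),\ x_{j+1,\eta}(s')\in\Delta_{z(j,\eta,s')} .
\end{equation}
By \eqref{Reach} and \eqref{Box}, all timelike curves from $z^-$ to $z^+$ lie in $S\cap\pi^{-1}(O)$. Therefore (a) gives $\Delta_z\subseteq B_{C\delta}(z)$. Let $b_z$ and $H_z$ be the quantities which Proposition \ref{PropShadow} associates with $\Delta_z$.

\emph{Upper bound.} For $y\in O$, the curve $\{\sigma<3s\}\cap\pi^{-1}(y)$ is timelike and lies in $S$. By (a) it is an $A$-Lipschitz graph over an $x_0$-interval of length at most $2\varepsilon$. The points of $Z$ belong to a lattice of spacing $\delta$, so the curve meets at most $C/\delta$ of the balls $B_{C\delta}(z)$. Integrating over $y\in O$ gives $\sum_z|\pi(\Delta_z)|\leq C/\delta$. By Proposition \ref{PropShadow},
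\begin{equation}\label{Upper}
\sum_{z\in Z}b_z^{d-1}H_z\leq Cs/\delta .
\end{equation}

\emph{Lower bound.} Fix $s'$ and $\eta$. By \eqref{Var} and \eqref{Both} we have $c_0a(s)\leq\sum_{j<J}b_{z(j,\eta,s')}$. H\"older's inequality turns this into
\[
\sum_{j<J}b_{z(j,\eta,s')}^{d-1}\geq c\,a(s)^{d-1}\delta^{d-2}.
\]
There are at least $c\delta^{1-d}$ values of $\eta$, and different pairs $(j,\eta)$ give different points $z$. Each of these points satisfies $\sigma(z^+)<s'<\sigma(z^-)$ by \eqref{Both}. Hence
\[
\sum_{z\in Z:\ \sigma(z^+)<s'<\sigma(z^-)}b_z^{d-1}\geq c\,a(s)^{d-1}/\delta .
\]
Integrating over $s'\in[s,2s]$ yields $\sum_zb_z^{d-1}H_z\geq cs\,a(s)^{d-1}/\delta$.

Comparing this with \eqref{Upper}, we find that $a(s)$ is bounded as $s\to0$. This contradicts \eqref{Asymp} and proves Theorem \ref{ThmInt}. \qed

\section{Killing fields and the geodesic flow}\label{SecFlow}

From now on $M=\Mmax$.

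\subsection{Curves of finite length in a parallel frame}

The Killing field $\xi=\partial_t$ is a constant multiple of $v\partial_v-u\partial_u$. The two-form $h=r\,dt\wedge dr$ is $r$ times the area form of $g_Q$. Both are smooth on $M$. (The form $h$ is the closed conformal Killing--Yano tensor of the spacetime, see \cite{FKK}.) The warped product formulas give
\begin{equation}\label{ODE}
\nabla_Vh=V^\flat\wedge\xi^\flat,\qquad\nabla_V\xi^\flat=(d-2)m\,r^{-d}\,h(V,\cdot)
\end{equation}
for all vectors $V$, and
\begin{equation}\label{Alg}
r\,dr=h(\xi,\cdot),\qquad h_{\alpha\mu}h_\beta{}^\mu=-r^2(g_Q)_{\alpha\beta},\qquad h_{\alpha\beta}h^{\alpha\beta}=-2r^2,\qquad g(\xi,\xi)=-D .
\end{equation}
The next lemma says that $M$ is b-complete, in the sense of Schmidt \cite{Sch}, away from $r=0$.

\begin{lemma}\label{LemB}
Let $c:[0,1)\to M$ be piecewise smooth on compact intervals. Suppose that the components of $\dot c$ in a parallel frame are integrable and that $\inf r\circ c>0$. Then $c$ converges in $M$.
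\end{lemma}

\begin{proof}
We take all components in the parallel frame, in which $g$ is constant. Along $c$, \eqref{ODE} is a linear system with integrable coefficients, so $h$ and $\xi$ are bounded. By \eqref{Alg}, so are $r$, $dr$ and $g_Q$, and then also $\rg=r^{-2}(g-g_Q)$. Thus $r$ stays in a compact subset of $(0,\infty)$, and the projection of $c$ to $\Sd$ converges.

The form $\xi^\flat$ is a constant multiple of $\Omega(v\,du-u\,dv)$, while $v\,du+u\,dv=-F'dr$. Hence $v\,du$ is bounded. Now
\[
\nabla du=\frac{\Omega'}{\Omega F'}\,(v\,du)\otimes du+\frac{r\,u}{\Omega F'}\,\rg .
\]
So $(u,du)$ also solves a linear system with integrable coefficients, and $u$ converges. By symmetry $v$ converges. The limit lies in $M$ because $r$ is bounded below.
\end{proof}

\begin{corollary}\label{CorGeo}
Let $\gamma:[0,T)\to M$, $T<\infty$, be an inextendible geodesic of any causal character with angular momentum $\ell\neq0$. Then $r\simeq(T-s)^{2/(d+2)}$, and $t$ is bounded, as $s\to T$.
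\end{corollary}

\begin{proof}
A geodesic with an endpoint can be extended, so $\liminf r=0$ by Lemma \ref{LemB}. With the conserved energy $e=D\dot t$ we have
\[
\dot r^2=e^2+D\big(g(\dot\gamma,\dot\gamma)-\ell^2r^{-2}\big)=(1+o(1))\,2m\ell^2r^{-d}\qquad\text{as }r\to0 .
\]
Thus $r$ has no critical points where it is small, and it eventually decreases to $0$ at the stated rate. Finally, $\dot t=e/D$ is bounded near $T$.
\end{proof}

\subsection{Conservation laws on the extension}

Let $\tM$ be an extension with Christoffel symbols in $L^1_{\loc}$, and let $U$ be a chart of $\tM$. We use coordinates $(x,w)$ on $TU$ and extend functions by zero over $E$. The geodesic flow $\Phi_s$ on $TM$ is generated by $X=w\cdot\partial_x-\Gamma(w,w)\cdot\partial_w$. It preserves the Liouville measure $d\mu=|\det g|\,dx\,dw$. Below, $\dv$ is the Euclidean divergence in $(x,w)$.

\begin{proposition}\label{PropFlux}
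Let $f$ be a bounded $C^1$ function on $T(U\cap M)$ with $Xf\in L^1_{\loc}(U\times\R^n)$. Then for all $\phi\in C_c^\infty(U\times\R^n)$,
\[
\int_{T(U\cap M)}\dv(\phi fX)\,dx\,dw=0 .
\]
\end{proposition}

\begin{proof}
Put $\psi=\phi f/|\det g|$. Extended by zero, this is a $C^1$ function on $TM$. We have $X\psi\,d\mu=\dv(\phi fX)\,dx\,dw$, and both $\psi$ and $X\psi$ lie in $L^1(\mu)$. We must show that $\int X\psi\,d\mu=0$. Let $(-T^-(z),T^+(z))$ be the interval on which the orbit of $z\in TM$ exists.

\step{1} For almost every $z$ with $T^+(z)<\infty$, we have $\psi(\Phi_sz)\to0$ as $s\to T^+(z)$. The same holds at $-T^-(z)$.
\medskip

By Fubini's theorem and the invariance of $\mu$, the function $s\mapsto X\psi(\Phi_sz)$ is integrable on $[0,T^+(z))$ for almost every such $z$. So the limit exists. Suppose that it is non-zero on a set of positive measure. The condition $\ell=0$ defines a null set. By Corollary \ref{CorGeo} there are then a set $Z$ with $0<\mu(Z)<\infty$ and constants $C,s_0>0$ with the following property. For $z\in Z$ we have $s_0<T^+(z)\leq C$, and at $\Phi_sz$
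\[
|\psi|\geq C^{-1},\qquad r\leq C(T^+(z)-s)^{2/(d+2)},\qquad|t|\leq C\qquad\text{whenever }0<T^+(z)-s<s_0 .
\]

Let $\delta$ be small. Divide $Z$ into the $O(\delta^{-1})$ sets $Z_j=Z\cap\{j\delta<T^+\leq(j+1)\delta\}$. One of them has measure $\gtrsim\delta$, and so does its image $Z'=\Phi_{j\delta}(Z_j)$. On $Z'$ we have $|\psi|\geq C^{-1}$, so $|w|$ and $|\det g|$ are bounded there. Since $d\mu=|\det g|^{1/2}\,d\mathrm{vol}_g\,dw$, and $d\mathrm{vol}_g=r^{d-1}dt\,dr\,d\omega$, we obtain
\[
\delta\lesssim\mu(Z')\lesssim\mathrm{vol}_g\big\{r\leq C\delta^{2/(d+2)},\ |t|\leq C\big\}\lesssim\delta^{2d/(d+2)} .
\]
This is false for small $\delta$, because $d>2$. The argument at $-T^-$ is the same.

\step{2} We integrate along the flow.
\medskip

By Step 1, for almost every $z$,
\[
\psi(\Phi_\delta z)\,1_{\{T^+(z)>\delta\}}-\psi(z)=\int_0^\delta X\psi(\Phi_sz)\,1_{\{T^+(z)>s\}}\,ds .
\]
The map $\Phi_s$ takes $\{T^+>s\}$ onto $\{T^->s\}$. Integration in $z$ therefore gives
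\[
-\int_{\{T^-\leq\delta\}}\psi\,d\mu=\int_0^\delta\int_{\{T^->s\}}X\psi\,d\mu\,ds=\delta\int X\psi\,d\mu+o(\delta).
\]
On $\{T^-\leq\delta\}$, Step 1 also gives $|\psi(z)|\leq\int_0^{T^-(z)}|X\psi(\Phi_{-s}z)|\,ds$ almost everywhere. Hence the left side is at most $\delta\int_{\{T^-\leq\delta\}}|X\psi|\,d\mu=o(\delta)$ in absolute value. The proposition follows.
\end{proof}

\begin{corollary}\label{CorRem}
The set $E$ has measure zero. In every chart, the function $\mathcal G=\log(|g|+|g^{-1}|)$ belongs to $W^{1,1}_{\loc}$, and $|\partial\mathcal G|\lesssim|\Gamma|$.
\end{corollary}

\begin{proof}
Let $f=f(x)$ be bounded and $C^1$ on $U\cap M$, with $\partial f\in L^1_{\loc}(U)$. Take $\phi=\phi_1(x)\phi_2(w)$ with $\int w^\alpha\phi_2\,dw=\delta^\alpha_\beta$. The divergence in $w$ integrates to zero on each fibre, so Proposition \ref{PropFlux} gives $\int_{U\cap M}\partial_\beta(\phi_1f)\,dx=0$. That is, $f1_M$ has the weak gradient $(\partial f)1_M$.

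With $f=1$ we see that $1_M$ is locally constant almost everywhere. As $\tM$ is connected, $E$ is null. Next, $\nabla g=0$ gives $|\partial\mathcal G|\lesssim|\Gamma|$ on $M$. Apply the above to $f=j\tanh(\mathcal G/j)$, and let $j\to\infty$ using the Poincar\'e inequality.
\end{proof}

We also need a velocity averaging lemma. It is a special case of known results \cite{GLPS,DLM}, and we include the short proof.

\begin{lemma}\label{LemAv}
Let $f_k,G_k,H_k$ be supported in $\overline{B_2}\times\overline{B_1}\subseteq\R^n_y\times\R^n_w$ and satisfy
\[
w\cdot\partial_yf_k=\dv_wG_k+H_k
\]
in the sense of distributions. Suppose that $\|f_k\|_\infty+\|G_k\|_1+\|H_k\|_1$ is bounded. Then the functions $\bar f_k=\int f_k\,dw$ form a precompact set in $L^1(B_2)$.
\end{lemma}

\begin{proof}
We omit the index $k$. Let $P_j$ be a smooth Littlewood--Paley projection in $y$ to frequencies $\simeq2^j$, $j\geq1$. Put $\eta=P_j(1_{B_2}\operatorname{sign}P_j\bar f)$ and $\lambda=2^{2j/3}$. Then $\|\eta\|_\infty+\|\eta\|_2\lesssim1$ and $\|\partial\eta\|_\infty\lesssim2^j$. The function $\psi(y,w)=\int_0^\infty e^{-\lambda s}\eta(y+sw)\,ds$ solves $\lambda\psi-w\cdot\partial_y\psi=\eta$. Hence
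\[
\|P_j\bar f\|_{L^1(B_2)}=\iint f\eta=\iint\big(\lambda\psi f+H\psi-G\cdot\partial_w\psi\big).
\]
We have $|\psi|+|\partial_w\psi|\lesssim\lambda^{-1}+2^j\lambda^{-2}\lesssim2^{-j/3}$. Moreover $\int_{B_1}\lambda^2(\lambda^2+(\zeta\cdot w)^2)^{-1}dw\lesssim\lambda/|\zeta|$, so Plancherel's theorem gives $\|\lambda\psi\|_{L^2(\R^n\times B_1)}\lesssim2^{-j/6}$. Thus $\|P_j\bar f\|_{L^1(B_2)}\lesssim2^{-j/6}$. This bound is summable in $j$, and the low frequency parts of the $\bar f_k$ are bounded and equicontinuous.
\end{proof}

\section{Proof of Theorem \ref{ThmDens}}\label{SecPfB}

Suppose that the theorem fails at a point of $E$, which we take as the origin of the chart. Writing $B_\rho=B_\rho(0)$, we then have
\begin{equation}\label{Small}
\Theta(\rho):=\rho^{-d}\int_{B_\rho}|\Gamma|\longrightarrow0\qquad\text{as }\rho\to0 .
\end{equation}
By Corollary \ref{CorRem}, tensors on $M$ are defined almost everywhere in the chart. Let $L_{ij}$, $1\leq i<j\leq d$, be the standard rotational Killing fields. Let $K(x)$ be the matrix whose rows are the components of $\xi^\flat$ and of the $L_{ij}^\flat$, and let $|K|$ be its operator norm.

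\step{1} For each $\varepsilon>0$ and all small $\rho$, we have $|g|+|g^{-1}|\leq\rho^{-\varepsilon}$ on at least $\frac9{10}$ of $B_\rho$.
\medskip

By Corollary \ref{CorRem} and the Poincar\'e inequality, the means of $\mathcal G$ over $B_\rho$ and $B_{\rho/2}$ differ by $O(\Theta(\rho))$. By \eqref{Small}, the mean over $B_\rho$ is therefore $o(\log\frac1\rho)$. Since $\mathcal G\geq0$, the claim follows from Markov's inequality.

\step{2} For each $\varepsilon>0$ there are arbitrarily small $\rho$ such that $|K|\leq\rho^{-\varepsilon}$ on at least $\frac9{10}$ of $B_\rho$.
\medskip

Let $\lambda(\rho)$ be the least number $\lambda\geq1$ such that $|K|\leq\lambda$ on at least $\frac9{10}$ of $B_\rho$. It suffices to find $C_1=C_1(d)\geq1$ such that
\begin{equation}\label{Iter}
\limsup_{\rho\to0}\frac{\lambda(\rho/\Lambda)}{\lambda(\rho)}\leq C_1\qquad\text{for every }\Lambda>1 .
\end{equation}
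Indeed, iteration then gives $\lambda(\rho)\lesssim\rho^{-\log(2C_1)/\log\Lambda}$ along a geometric sequence, and $\Lambda$ can be taken large.

Let $\rho_k\to0$. Choose a smooth $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put
\[
f_k(y,w)=\chi\big(|K(\rho_ky)w|^2/\lambda(\rho_k)^2\big),\qquad\Gamma_k(y)=\rho_k\Gamma(\rho_ky).
\]
Since $Kw$ is conserved along geodesics, Proposition \ref{PropFlux} gives
\[
w\cdot\partial_yf_k=\dv_w\big(f_k\Gamma_k(w,w)\big)-f_k\dv_w\Gamma_k(w,w)
\]
in the sense of distributions, \emph{across} $E$. By \eqref{Small}, $\Gamma_k\to0$ in $L^1_{\loc}(\R^n)$. Along a subsequence, $f_k$ converges weakly-$*$ to a function $f$ with $0\leq f\leq1$ and $w\cdot\partial_yf=0$ on $\R^n\times\R^n$.

Fix a smooth probability density $\phi(w)$ whose set of positivity is the open unit ball. Apply Lemma \ref{LemAv} to $\phi f_k$ multiplied by a cutoff in $y$. Along a further subsequence,
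\[
A_k:=\int f_k\phi\,dw\longrightarrow A_\infty:=\int f\phi\,dw\qquad\text{in }L^1(B_1).
\]
Each $A_k$ vanishes on at least $\frac9{10}$ of $B_1$. Hence $\mathcal Z=B_1\cap\{A_\infty=0\}$ fills at least $\frac9{10}$ of $B_1$, and $f=0$ almost everywhere on $\mathcal Z\times B_1$.

We have $f(y,w)=f(y+4w,w)$ almost everywhere. So for almost every $y\in B_1$, the function $f(y,\cdot)$ vanishes almost everywhere on $\frac14(\mathcal Z-y)$. This is a subset of $B_{1/2}$ whose measure is bounded below. Thus $A_\infty\leq1-2\vartheta$ on $B_1$, with $\vartheta=\vartheta(d)>0$. Consequently $A_k\leq1-\vartheta$ outside a subset of $B_1$ whose measure tends to zero.

The set $\{w:f_k(y,w)<1\}$ lies in a slab of width $O(\lambda(\rho_k)/|K(\rho_ky)|)$. Therefore $A_k(y)\leq1-\vartheta$ implies $|K(\rho_ky)|\leq C_1\lambda(\rho_k)$, where $C_1\geq1$ depends only on $d$. For fixed $\Lambda$ and large $k$, this bound holds on $\frac9{10}$ of $B_{1/\Lambda}$. The sequence $\rho_k$ was arbitrary, so \eqref{Iter} follows.

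\step{3} We derive a differential inequality.
\medskip

On $M$ put $\mathcal N=|g|+|g^{-1}|+|\xi^\flat|+|h|\geq1$. By \eqref{Alg}, $r^2\lesssim|g^{-1}|^2|h|^2$ and $r^{2-d}\lesssim1+|g^{-1}||\xi^\flat|^2$. Together with \eqref{ODE} and $r\,dr=h(\xi,\cdot)$, this gives an exponent $\kappa=\kappa(d)\geq1$ such that
\begin{equation}\label{Ineq}
r+r^{-1}+|\partial r|\lesssim\mathcal N^\kappa,\qquad|\partial\log\mathcal N|\lesssim|\Gamma|+\mathcal N^\kappa .
\end{equation}

Furthermore, $\sum L_{ij}^\flat\otimes L_{ij}^\flat=r^4\rg$, and the trace of this tensor is $(d-1)r^2$. So $r$, $r^{-1}$ and $g_Q=g-r^2\rg$ are bounded polynomially in terms of $|g|+|g^{-1}|+|K|$. The same is true of $h$, because
\[
h_{\alpha\beta}^2=r^2\big((g_Q)_{\alpha\beta}^2-(g_Q)_{\alpha\alpha}(g_Q)_{\beta\beta}\big).
\]
Thus $\mathcal N$ is bounded polynomially in terms of $|g|+|g^{-1}|+|K|$. Put $\varepsilon=\frac1{4\kappa}$. Steps 1 and 2, applied with a smaller exponent, provide arbitrarily small $\rho_0$ such that
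\begin{equation}\label{Start}
\mathcal N\leq\rho_0^{-\varepsilon}\quad\text{on at least }\tfrac8{10}\text{ of }B_{\rho_0}.
\end{equation}

\step{4} We construct a polygon which converges to the origin and has its limit in $M$.
\medskip

Let $\eta>0$ be small, and put $\rho_j=2^{-j}\rho_0$. Write $I(x,y)$ for the integral of $|\Gamma|$ over the segment $[x,y]$. The mean of $I$ over $B_\rho\times B_{\rho/2}$ is $O(\Theta(\rho))$. To see this, change variables from $x$ or from $y$ to $(1-s)x+sy$, according to whether $s\leq\frac12$ or $s\geq\frac12$.

Let $\mathcal Y_j$ be the set of $x\in B_{\rho_j}$ such that the mean of $I(x,\cdot)$ over $B_{\rho_{j+1}}$ is at most $\eta/10$. If $\rho_0$ is small, then by \eqref{Small} every $\mathcal Y_j$ fills at least $\frac9{10}$ of $B_{\rho_j}$. For $x\in\mathcal Y_j$ we have $I(x,\cdot)\leq\eta$ on at least $\frac9{10}$ of $B_{\rho_{j+1}}$. Using \eqref{Start}, we can thus choose successively points $x_j\in\mathcal Y_j$ with
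\[
x_0\in M,\qquad\mathcal N(x_0)\leq\rho_0^{-\varepsilon},\qquad I(x_j,x_{j+1})\leq\eta .
\]

We show by induction that $[x_j,x_{j+1}]\subseteq M$ and that $\mathcal N\leq\rho_{j+1}^{-\varepsilon}$ on this segment. Assume that $x_j\in M$ and $\mathcal N(x_j)\leq\rho_j^{-\varepsilon}$. As long as the segment stays in $M$ and $\mathcal N\leq2\rho_j^{-\varepsilon}$, the inequality \eqref{Ineq} bounds the increase of $\log\mathcal N$ by $C\eta+C\rho_j^{3/4}$. This is at most $\varepsilon\log2$ if $\eta$ and $\rho_0$ are small. So $\mathcal N\leq\rho_{j+1}^{-\varepsilon}$ up to the first point outside $M$, if there is one. On this part of the segment $r$ is bounded below by \eqref{Ineq}. A parallel frame and its dual have bounded components there, because $I(x_j,x_{j+1})<\infty$. By Lemma \ref{LemB} this part converges in $M$, so the segment does not leave $M$. This completes the induction.

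Let $c$ be the polygon through the points $x_j$. By \eqref{Ineq} we have $r(x_j)\gtrsim\rho_j^{1/4}$, whereas the total variation of $r$ along $c$ after $x_j$ is $\lesssim\sum_{i\geq j}\rho_i^{3/4}\lesssim\rho_j^{3/4}$. Taking $j$ large, we see that $r$ is bounded below on $c$.

The components of a parallel coframe grow by a factor of at most $e^{C\eta}\leq\sqrt2$ along each segment, if $\eta$ is small. So the length of $c$ in a parallel frame is $\lesssim\sum_j2^{j/2}\rho_j<\infty$. By Lemma \ref{LemB}, $c$ converges in $M$. But $c$ converges to the origin, which lies in $E$. This contradiction proves Theorem \ref{ThmDens}. \qed

\begin{thebibliography}{99}

\bibitem{CS} {\sc Cameron, P., and Sbierski, J.} Spherically symmetric inextendibility of weak null singularities with Christoffel symbols in $L^s_{\loc}$. arXiv:2609.05167 (2026).

\bibitem{Ch} {\sc Christodoulou, D.} {\em The formation of black holes in general relativity}. European Mathematical Society, 2009.

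\bibitem{CK} {\sc Chru\'sciel, P., and Klinger, P.} The annoying null boundaries. {\em J. Phys. Conf. Ser. 968} (2018), 012003.

\bibitem{DLM} {\sc DiPerna, R., Lions, P.-L., and Meyer, Y.} $L^p$ regularity of velocity averages. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8} (1991), 271--287.

\bibitem{EG} {\sc Evans, L., and Gariepy, R.} {\em Measure theory and fine properties of functions}. CRC Press, 1992.

\bibitem{FKK} {\sc Frolov, V., Krtou\v{s}, P., and Kubiz\v{n}\'ak, D.} Black holes, hidden symmetries, and complete integrability. {\em Living Rev. Relativ. 20} (2017), 6.

\bibitem{GL} {\sc Galloway, G., and Ling, E.} Some remarks on the $C^0$-(in)extendibility of spacetimes. {\em Ann. Henri Poincar\'e 18} (2017), 3427--3447.

\bibitem{GLS} {\sc Galloway, G., Ling, E., and Sbierski, J.} Timelike completeness as an obstruction to $C^0$-extensions. {\em Comm. Math. Phys. 359} (2018), 937--949.

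\bibitem{GLPS} {\sc Golse, F., Lions, P.-L., Perthame, B., and Sentis, R.} Regularity of the moments of the solution of a transport equation. {\em J. Funct. Anal. 76} (1988), 110--125.

\bibitem{GKS} {\sc Grant, J., Kunzinger, M., and S\"amann, C.} Inextendibility of spacetimes and Lorentzian length spaces. {\em Ann. Global Anal. Geom. 55} (2019), 133--147.

\bibitem{Gu1} {\sc Gunara, B.} Warped spacelike singularities and the $C^0$-inextendibility of Birmingham-Kottler spacetimes. arXiv:2607.14741 (2026).

\bibitem{Gu2} {\sc Gunara, B.} The $C^0$-inextendibility of Kerr spacetimes. arXiv:2610.35012 (2026).

\bibitem{HS} {\sc Heinzle, J., and Steinbauer, R.} Remarks on the distributional Schwarzschild geometry. arXiv:gr-qc/0112047 (2001).

\bibitem{Mi} {\sc Miethke, B.} $C^0$-inextendibility of the Kasner spacetime. arXiv:2408.05257 (2024).

\bibitem{MS} {\sc Minguzzi, E., and Suhr, S.} Some regularity results for Lorentz--Finsler spaces. {\em Ann. Global Anal. Geom. 56} (2019), 597--611.

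\bibitem{Mo} {\sc Mosani, K.} $C^0$-inextendibility of a class of warped-product black hole spacetimes. arXiv:2606.25755 (2026).

\bibitem{MSS} {\sc Mosani, K., S\"amann, C., and Solanki, K.} $C^0$-inextendibility of a class of Vaidya spacetimes. arXiv:2611.02133 (2026).

\bibitem{ON} {\sc O'Neill, B.} {\em Semi-Riemannian geometry}. Academic Press, 1983.

\bibitem{Pa} {\sc Pansu, P.} Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative. {\em Ann. Acad. Sci. Fenn. Ser. A I Math. 14} (1989), 177--212.

\bibitem{Sb1} {\sc Sbierski, J.} The $C^0$-inextendibility of the Schwarzschild spacetime and the spacelike diameter in Lorentzian geometry. {\em J. Differential Geom. 108} (2018), 319--378. arXiv:1507.00601.

\bibitem{Sb2} {\sc Sbierski, J.} On the proof of the $C^0$-inextendibility of the Schwarzschild spacetime. arXiv:1711.11380 (2017).

\bibitem{Sb3} {\sc Sbierski, J.} On holonomy singularities in general relativity and the $C^{0,1}_{\loc}$-inextendibility of spacetimes. {\em Duke Math. J. 171} (2022). arXiv:2007.12049.

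\bibitem{Sch} {\sc Schmidt, B.} A new definition of singular points in general relativity. {\em Gen. Relativity Gravitation 1} (1971), 269--280.

\bibitem{St} {\sc Stoica, O.-C.} Schwarzschild singularity is semi-regularizable. arXiv:1111.4837 (2011).

\end{thebibliography}

\end{document}
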